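\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\mathbf{R}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\D}{\mathcal D}
\newcommand{\Aw}{{\bf (A3w)}}
\newcommand{\CI}{{\bf (CI)}}
\newcommand{\ip}[2]{\left<#1,#2\right>}

\begin{document}

\title[Bounded geometry from the MTW condition]
{Bounded geometry from the Ma-Trudinger-Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ma-Trudinger-Wang condition, which governs the continuity of optimal maps on a closed Riemannian manifold, forces the sectional curvature to be non-negative. We show that it also bounds the curvature from above, and the injectivity radius from below, in terms of the volume of a single ball. This solves the compactness problem for the condition in the absence of collapse. In every dimension, closed manifolds which satisfy it with bounded diameter and volume bounded below form a $C^{1,\alpha}$ precompact class, with finitely many diffeomorphism types and no singular limits. A complete manifold which satisfies it, and has convex injectivity domains and Euclidean volume growth, is $\Real^n$. The proofs rest on the expression of Lee and McCann for the cross-curvature in terms of Jacobi fields.
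\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth, complete, connected Riemannian manifold of dimension $n\geq2$ without boundary, and let $c=d^2/2$. The theory of optimal transportation on $M$ starts from the following problem:

Given two probability densities, find a map $\varphi:M\longrightarrow M$ which carries the first to the second and makes the mean of $c(x,\varphi(x))$ as small as possible.

On a closed manifold the optimal map exists and is unique \cite{Mc}. Its continuity depends on the sign condition \Aw\ for the curvature of Ma, Trudinger and Wang (MTW) \cite{MaTrWa,Lo}, and on the convexity \CI\ of the injectivity domains (see Section \ref{background} for the definitions). Figalli, Rifford and Villani \cite{FiRiVi2} proved that both are necessary for continuity. On closed manifolds \Aw\ implies \CI. This was shown for nonfocal manifolds in \cite{LoVi,FiGaRi}, and in general in the recent preprint \cite{OA1}. Its companion \cite{OA2} shows that \Aw\ is also sufficient for continuity.

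Much less is known about the metrics which satisfy \Aw. Loeper \cite{Lo} showed that their sectional curvature is non-negative. The converse fails: Kim \cite{Ki} found counterexamples among smoothed cones, and Figalli, Rifford and Villani \cite{FiRiVi1} among flattened ellipsoids. Further necessary conditions, at points where a sectional curvature vanishes, appear in \cite{FiRiVi1,Le}, and a rigidity theorem under a stronger condition appears in \cite{Leb}. In another direction, Villani \cite{Vi} proved that the MTW condition survives Gromov-Hausdorff convergence under additional uniform hypotheses, and Lebedeva, Petrunin and Zolotov \cite{LePeZo} related it to a comparison property of metric spaces. These works leave open the compactness problem for the condition:

Can manifolds satisfying \Aw\ develop unbounded curvature, or converge to a singular space, without collapsing?

In this paper, we show that they cannot. Let $\omega_n$ be the volume of the unit ball in $\Real^n$.

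\begin{thm}[Non-collapsing implies bounded geometry]\label{main}
For each $n\geq2$ and $\vartheta>0$ there is a constant $C=C(n,\vartheta)$ with the following property. If $M$ satisfies \Aw\ and \CI, and $\vol\,B(p,r)\geq\vartheta\omega_nr^n$, then the injectivity radius and the sectional curvatures at $p$ satisfy
\[
\inj(p)\geq r/C,\qquad 0\leq\sec_p\leq C/r^2.
\]
\end{thm}

We know of no earlier estimate of either kind, even for surfaces. Both are false if \Aw\ and \CI\ are replaced by positivity of the curvature, as one sees by rounding the tip of a cone. The volume hypothesis cannot be dropped (Example \ref{collapse}). For closed $M$ the hypothesis \CI\ is redundant by \cite{OA1}. We keep it in the statements, so that no proof below depends on that preprint.

\begin{thm}[Compactness and finiteness]\label{compact}
Fix $n\geq2$ and $D,v_0>0$. The closed $n$-manifolds satisfying \Aw\ and \CI, with diameter at most $D$ and volume at least $v_0$, fall into finitely many diffeomorphism types. Every sequence of them has a subsequence which converges, modulo diffeomorphisms and in $C^{1,\alpha}$ for all $\alpha<1$, to a Riemannian metric on a closed $n$-manifold.
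\end{thm}

Under a lower curvature bound alone, limits may be singular. Finiteness of diffeomorphism types is then known for $n\geq5$ \cite{GrPeWu}, by topological methods which do not reach smooth structures in dimension four. Theorem \ref{main} also gives a rigidity statement.

\begin{thm}[Euclidean volume growth forces flatness]\label{growth}
If $M$ satisfies \Aw\ and \CI, and $\limsup_{r\to\infty}r^{-n}\vol\,B(p,r)>0$, then $M$ is isometric to $\Real^n$.
\end{thm}

Finally, the examples of \cite{Ki,FiRiVi1} point to a general principle: concentrated curvature makes optimal maps discontinuous.

\begin{thm}[Large curvature yields discontinuous maps]\label{discont}
Fix $n\geq2$ and $D,v_0>0$. There is a constant $C$ such that every closed $n$-manifold with diameter at most $D$, volume at least $v_0$, and one sectional curvature larger than $C$, carries two probability densities, bounded away from zero and infinity, whose optimal map is discontinuous.
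\end{thm}

Our method comes from Lee and McCann \cite{LeMc}, who expressed the cross-curvature as a second derivative of their Jacobi map; a related Riemannian formula was found independently by Figalli, Rifford and Villani. Thus \Aw\ is a convexity property of the Jacobi map. We show that this property forces superlinear growth, whereas near the tip of a smoothed cone the Jacobi map grows linearly. This gives the bound on the injectivity radius.

Lee and McCann also observed that a small perturbation of the free action changes the Jacobi map, to first order, by a weighted integral of the curvature term along a line. They used this to construct costs satisfying the MTW condition. We use it in the opposite direction. At small scales the metric is such a perturbation, so \Aw\ constrains the X-ray transform of its curvature, and a variant of the classical Abel inversion then bounds the curvature itself. The passage from almost maximal volume to regularity recalls Anderson's theorem for bounded Ricci curvature \cite{An}, although the mechanism here is different.

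\section{Background: Cross-curvature and the Jacobi Map}\label{background}

In this section, we fix notation and state the results to be quoted. The \emph{injectivity domain} $\D_x\subset T_xM$ is the set of $v$ such that $t\longmapsto\exp_x(tv)$ is minimizing on an interval $[0,T]$ with $T>1$. It is open and star-shaped, and $\exp_x$ maps it diffeomorphically onto a set of full measure. We write $j_x(v)$ for the Jacobian of $\exp_x$ at $v\in\D_x$.

\begin{defn}[Cross-curvature]
For $v\in\D_x$ and $u,w\in T_xM$, put
\[
\mathcal C_x(u,v,w)=-\frac32\,\partial_s^2\partial_t^2\,
c\big(\exp_x(tu),\exp_x(v+sw)\big)\Big|_{s=t=0}.
\]
\end{defn}

The two conditions on $M$ are the following.
\begin{description}
\item[\Aw] $\mathcal C_x(u,v,w)\geq0$ whenever $v\in\D_x$ and $\ip uw=0$.
\item[\CI] $\D_x$ is convex for every $x$.
\end{description}
Both are unchanged when the metric is rescaled.

\begin{thm}[Necessary conditions for continuity \cite{FiRiVi2}]\label{necessary}
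Let $M$ be closed. If the optimal map is continuous for every pair of probability densities bounded away from zero and infinity, then \Aw\ and \CI\ hold.
\end{thm}

\begin{defn}[Jacobi map]
For $v\in\D_x$ and $u\in T_xM$, let $J$ be the Jacobi field along $s\longmapsto\exp_x(sv)$ with $J(0)=u$ and $J(1)=0$. The Jacobi map is $\mathcal J_x(v)u=J'(0)$. We set
\[
G_x(v)=\Id+\mathcal J_x(v),\qquad
H_x(v)=\frac{d}{dt}\frac{G_x(tv)}t\Big|_{t=1}.
\]
\end{defn}

The operator $G_x$ depends smoothly on $v\in\D_x$ and vanishes in a flat manifold. We drop the subscript $x$ when it is fixed.

\begin{thm}[The formula of Lee and McCann {\cite[Theorem 3.1]{LeMc}}]\label{LM}
We have $\mathcal C_x(u,v,w)=\frac32\partial_s^2\ip{G_x(v+sw)u}u\big|_{s=0}$. Hence \Aw\ holds if and only if, for all $x$ and $u$, the function $v\longmapsto\ip{G_x(v)u}u$ is convex on every segment in $\D_x$ whose direction is orthogonal to $u$.
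\end{thm}

Identify the tangent spaces along $\gamma(s)=\exp_x(sv)$ by parallel transport, and write the Jacobi equation as $J''+R_sJ=0$. Thus $R_s$ is symmetric, with trace $\Ric(\dot\gamma,\dot\gamma)$. The next facts hold in any manifold and are proved in the Appendix. Part (3) is a Riemannian form, with an error bound, of the perturbation formula in \cite[Section 5]{LeMc}.

\begin{thm}[Identities for the Jacobi map]\label{identities}
Let $v\in\D_x$.
\begin{enumerate}
\item $\Id-G(v)$ is the Hessian of $c(\cdot,\exp_xv)$ at $x$. The operator $G(v)$ is symmetric, and $G(v)v=0$.
\item $G(v)\geq\int_0^1(1-s)^2R_s\,ds$.
\item If $k=\int_0^1\|R_s\|\,ds\leq\frac12$, then $\big\|G(v)-\int_0^1(1-s)^2R_s\,ds\big\|\leq2k^2$.
\item $j_x(v)=\det(\Id+H(v))^{-1/2}$.
\end{enumerate}
\end{thm}

\section{The MTW Condition and the Growth of the Jacobi Map}

In this section, we assume \Aw\ and work in a single tangent space. We begin with segments through the origin, which give in particular Loeper's theorem.

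\begin{thm}[Radial convexity]\label{radial}
The sectional curvature is non-negative. For $v\in\D_x$ and $0<t\leq1$,
\begin{equation}\label{radialineq}
0\leq G(tv)\leq tG(v)\leq G(tv)+H(v),\qquad H(v)\geq0.
\end{equation}
Moreover $j_x(v)\leq1$ and $\|H(v)\|\leq j_x(v)^{-2}$. If $2v\in\D_x$, then $H(v)\leq G(2v)$.
\end{thm}

\begin{proof}
Since $G(tv)v=0$, the function $f(t)=\ip{G(tv)u}u$ depends only on the component of $u$ orthogonal to $v$. It is therefore convex, by Theorem \ref{LM}. By Theorem \ref{identities}(3), $f(t)=\frac13t^2\ip{R_0u}u+O(t^3)$. It follows that $R_0\geq0$, that $f\geq0$, and that $f(t)/t$ is non-decreasing. In particular $H(v)\geq0$. The tangent line of $f$ at $t=1$ gives
\[
G(tv)\geq tG(v)+(t-1)H(v)
\]
whenever $t\geq0$ and $tv\in\D_x$. This yields the rest of (\ref{radialineq}) and, at $t=2$, the last assertion. The statements about $j_x$ follow from Theorem \ref{identities}(4).
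\end{proof}

If the closed ball of radius $t$ lies in $\D_x$, let
\[
N(t)=\max_{|v|=t}\|G(v)\|.
\]
By (\ref{radialineq}), $N(t)/t$ is non-decreasing. Segments which miss the origin give more.

\begin{thm}[Superlinear growth]\label{superlinear}
There is a universal constant $\lambda\in(0,1)$ such that, if $\D_x$ contains the closed ball of radius $T$, then
\[
N(t)\leq2\,(t/T)^{1+\lambda}N(T)\qquad\text{for }0<t\leq T.
\]
\end{thm}

\begin{proof}
Let $\nu(t)=N(t)/t$ and suppose $2t\leq T$. Choose $|v|=t$ and a unit vector $u\perp v$ with $\ip{G(v)u}u=N(t)$. The plane of $u$ and $v$ has an orthonormal basis $\xi,w$ such that $v=a(\xi+3w)$, where $a=t/\sqrt{10}$. Put
\[
v_s=a(\xi+sw),\qquad f(s)=\ip{G(v_s)\xi}\xi,\qquad
\psi(s)=\frac{s^2}{\sqrt{1+s^2}}.
\]
For $s\in[2,4]$ we have $|v_s|=a\sqrt{1+s^2}\leq2t$, and the component of $\xi$ orthogonal to $v_s$ has squared length $s^2/(1+s^2)$. Therefore
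\[
f(3)=a\psi(3)\nu(t),\qquad f(s)\leq a\psi(s)\nu(2t).
\]
The function $f$ is convex by Theorem \ref{LM}, so
\[
\nu(t)\leq\frac{\psi(2)+\psi(4)}{2\psi(3)}\,\nu(2t).
\]
Since $\psi''(s)=(2-s^2)(1+s^2)^{-5/2}$ is negative on $[2,4]$, the ratio is less than $1$. It is greater than $\frac12$, and we write it as $2^{-\lambda}$. Iteration and the monotonicity of $\nu$ finish the proof.
\end{proof}

\section{The Injectivity Radius}

In this section, we assume \Aw\ and \CI\ and prove the first estimate of Theorem \ref{main}. Let $\theta_x(r)=\vol\,B(x,r)/(\omega_nr^n)$. By Theorem \ref{radial} and the Bishop-Gromov inequality, $\theta_x$ is non-increasing and at most $1$. We use the smoothed ratio
\begin{equation}\label{V}
\begin{split}
V_r(x)&=\frac{n+2}{2\omega_nr^n}\int_M\Big(1-\frac{d(x,y)^2}{r^2}\Big)_+dy\\
&=\int_0^1\theta_x(sr)\,(n+2)s^{n+1}\,ds.
\end{split}
\end{equation}
The first integrand is uniformly Lipschitz in $x$, and is differentiable at any given $x$ for almost every $y$. By dominated convergence, $V_r$ is differentiable everywhere, and
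\begin{equation}\label{gradV}
\nabla V_1(x)=\frac{n+2}{\omega_n}\int_{\D_x\cap\{|v|<1\}}v\,j_x(v)\,dv.
\end{equation}

On a cone, $V_r$ is smallest at the tip. The next theorem says that our hypotheses make $M$ almost Euclidean near every such point.

\begin{thm}[Critical points of the volume are almost Euclidean]\label{critical}
Given $\vartheta>0$, there are $\eps,s_0\in(0,1]$ depending only on $n$ and $\vartheta$ such that
\[
\theta_x(r)\geq\vartheta\ \text{ and }\ |\nabla V_r(x)|\leq\eps/r
\qquad\text{imply}\qquad\theta_x(s_0r)\geq\tfrac9{10}.
\]
\end{thm}

\begin{proof}
Rescale so that $r=1$, and let $U=\D_x\cap\{|v|<1\}$. We have $0<j_x\leq1$ and $\int_Uj_x\geq\vartheta\omega_n$. A thin slab carries less than half of this mass. So there is $\delta=\delta(n,\vartheta)\in(0,\frac12]$ with
\[
\int_U|\ip ve|\,j_x(v)\,dv\geq6\delta\omega_n
\]
for all unit vectors $e$. Take $\eps=2\delta$. Then (\ref{gradV}) gives $\int_U\ip ve_+j_x\,dv\geq2\delta\omega_n$. Put $A=\{v\in U\mid j_x(v)\geq\delta\}$. It follows that
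\begin{equation}\label{spread}
\text{for each unit vector $e$ there is $a\in A$ with }\ip ae\geq\delta,
\end{equation}
since otherwise the last integrand would be at most $\delta$ everywhere. As $\D_x$ is open and convex, separation by a hyperplane shows that $\D_x$ contains the closed ball of radius $\delta$.

Let $t=\delta/2$ and $\Lambda=\sup_A\|G\|$. By Theorem \ref{radial}, $\|H\|\leq\delta^{-2}$ on $A$, and so $s\|G(a)\|\leq N(s)+\delta^{-2}$ for $a\in A$ and $0<s\leq t$. With Theorem \ref{superlinear}, this gives
\begin{equation}\label{Lambda}
\Lambda\leq2s^\lambda t^{-1-\lambda}N(t)+\frac1{s\delta^2}<\infty.
\end{equation}

Next, we claim that
\begin{equation}\label{Nbound}
N(t)\leq4\Lambda/t^2.
\end{equation}
We may assume $N(t)>0$. Choose $|v|=t$ and a unit vector $u\perp v$ with $\ip{G(v)u}u=N(t)$. By (\ref{spread}) there is $a\in A$ with $\ip av\geq2t^2$. Then $w=a-v$ satisfies $\ip vw\geq t^2$ and $|w|\leq2$, so the angle $\alpha$ between $v$ and $w$ has $\cos\alpha\geq t/2$. Put
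\[
v'=v-\frac{\ip vw}{|w|^2}\,w,\qquad \xi=u-\frac{\ip uw}{\ip vw}\,v.
\]
Both vectors are orthogonal to $w$, with $|v'|=t\sin\alpha$ and $|\xi|\leq1/\cos\alpha$. The point $v$ lies on the segment $[v',a]$, which has direction $w$ and is contained in $\D_x$ by \CI. Since $G(v)v=0$, Theorem \ref{LM} gives
\[
N(t)=\ip{G(v)\xi}\xi\leq\max\big\{\ip{G(v')\xi}\xi,\ \Lambda/\cos^2\alpha\big\}.
\]
The projection of $\xi$ onto the span of $v$ and $w$ is a multiple of $v'$, and so is annihilated by $G(v')$. The remaining component of $\xi$ is also that of $u$, and has length at most $1$. Hence
\[
\ip{G(v')\xi}\xi\leq\|G(v')\|\leq N(t)\sin\alpha<N(t).
\]
The maximum is thus attained by the second entry, which proves (\ref{Nbound}).

Insert (\ref{Nbound}) into (\ref{Lambda}) and choose $s=s(n,\vartheta)$ small. We obtain $\Lambda\leq C$, and then $N(t)\leq C$, with $C=C(n,\vartheta)$. For $|v|\leq t/2$ it follows that $\|H(v)\|\leq N(2|v|)\leq C|v|$, and so $j_x(v)\geq(1+C|v|)^{-n/2}$. Integration over a small ball gives the result.
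\end{proof}

\begin{thm}[Volume bounds the injectivity radius]\label{injectivity}
If $\theta_p(r)\geq\vartheta$, then $\inj(p)\geq r/C(n,\vartheta)$.
\end{thm}

\begin{proof}
For $x\in B(p,r)$ and $s\leq2r$ we have $\theta_x(s)\geq\theta_x(2r)\geq2^{-n}\vartheta$. Take $\eps$ and $s_0$ from Theorem \ref{critical} for the constant $2^{-n}\vartheta$. Define $\sigma=s_0^{n+2}/20$, define $q>1$ by $q^{-n-2}=\sigma$, and fix an integer $k>1/\sigma$. Put
\[
r_i=\frac{\eps r}{k}\,q^{i-k},\qquad 0\leq i\leq k.
\]

We claim that $V_{r_0}(p)>\frac34$. Suppose not, and let $p_0=p$. Given $p_i$ with $i<k$ and $V_{r_i}(p_i)\leq\frac34$, let $x=p_{i+1}$ minimize the proper function $V_{r_i}+\eps\,d(\cdot,p_i)/r_i$. Then
\[
V_{r_i}(x)\leq V_{r_i}(p_i),\qquad d(x,p_i)\leq r_i/\eps,\qquad
|\nabla V_{r_i}(x)|\leq\eps/r_i.
\]
Each step has length less than $r/k$, so $x\in B(p,r)$. Theorem \ref{critical} gives $\theta_x(s_0r_i)\geq\frac9{10}$, while $\theta_x(r_i)\leq V_{r_i}(x)\leq\frac34$. Split the last integral in (\ref{V}) at $s=s_0$ for the radius $r_i$, and at $s=1/q$ for the radius $r_{i+1}$. The monotonicity of $\theta_x$ gives
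\[
V_{r_i}(x)\geq\theta_x(r_i)+2\sigma,\qquad
V_{r_{i+1}}(x)\leq\theta_x(r_i)+\sigma.
\]
Therefore $V_{r_{i+1}}(p_{i+1})\leq V_{r_i}(p_i)-\sigma$, and the construction continues. After $k$ steps we get $V_{r_k}(p_k)<0$, which is impossible.

Now let $v\in T_pM\setminus\D_p$. By \CI, $\D_p$ lies in a half-space whose boundary is within distance $|v|$ of the origin. Since $j_p\leq1$, the first integral in (\ref{V}) gives
\[
\tfrac34<V_{r_0}(p)\leq\tfrac12+C(n)\,|v|/r_0.
\]
Hence $|v|\geq r_0/(4C(n))$.
\end{proof}

\section{Curvature as a Small Perturbation}

In this section, we prove the upper bound for the curvature. Condition \CI\ is not needed here. Constants $C$, and those implied by $O(\cdot)$, depend only on $n$.

\begin{thm}[The injectivity radius bounds the curvature]\label{curvature}
Suppose that $M$ satisfies \Aw\ and that $\inj\geq1$ at every point of $B(o,1)$. Then $\sec_o\leq C(n)$.
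\end{thm}

We start with three weaker estimates. Let $x\in B(o,\frac12)$ and $v\in T_xM$ with $|v|=\frac12$. The geodesic from $\exp_x(-v)$ through $x$ to $\exp_xv$ is minimizing. So $c(\cdot,\exp_x(-v))+c(\cdot,\exp_xv)$ has a minimum at $x$, and Theorem \ref{identities}(1) gives $G_x(-v)+G_x(v)\leq2\,\Id$. Thus $N(\frac12)\leq2$, and Theorem \ref{superlinear} yields
\begin{equation}\label{small}
\|G_x(v)\|\leq C|v|^{1+\lambda}\qquad\text{for }|v|\leq\tfrac12.
\end{equation}
By Theorems \ref{identities}(4) and \ref{radial},
\begin{equation}\label{jacobian}
1-C|v|^{1+\lambda}\leq j_x(v)\leq1\qquad\text{for }|v|\leq\tfrac14.
\end{equation}
Let $\gamma$ be a unit speed geodesic starting at $x$. The trace of Theorem \ref{identities}(2), with $v=2\ell\dot\gamma(0)$, gives
\begin{equation}\label{xray}
\int_0^\ell\Ric(\dot\gamma,\dot\gamma)\,dt\leq\frac2\ell\,\mathrm{tr}\,G_x(v)\leq C\ell^\lambda
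\qquad\text{for }\ell\leq\tfrac14.
\end{equation}

Let $d\omega$ be the uniform probability measure on the unit sphere of $T_oM$, and let $\gamma_\omega(r)=\exp_o(r\omega)$. The mean radial curvature is
\[
K(r)=\frac1{n-1}\int\Ric(\dot\gamma_\omega(r),\dot\gamma_\omega(r))\,d\omega .
\]
It is continuous and non-negative, and $\int_0^{1/4}K\leq C$. Since $n(n-1)K(0)$ is the scalar curvature at $o$ and $\sec\geq0$, it is enough to bound $K(0)$.

Fix once and for all a Lipschitz function $\phi\geq0$, supported in $[1,2]$ and with integral $1$. For small $a>0$ put
\[
\tau=\lambda/4,\qquad\rho=a^{1-\tau},\qquad\kappa=\rho^{1+\lambda},\qquad
\chi(b)=\phi(b/a)/b.
\]
As $a\to0$, both $a/\rho=a^\tau$ and $\kappa\rho/a$ tend to zero. For $r>b$ let
\[
P_b(r)=\frac r{\sqrt{r^2-b^2}}-1.
\]
This kernel has integral $b$ over $(b,\infty)$. So the next theorem bounds a mean of $K$ near $o$ by a mean farther out, with constant exactly one.

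\begin{thm}[A mean value inequality]\label{meanvalue}
For all $a$ smaller than a dimensional constant,
\[
\int\chi(b)\Big[\int_0^bK\,dr-\int_b^\rho KP_b\,dr\Big]db
\leq Ca^{2\tau}\int_0^\rho K\,dr+C\kappa^2/a.
\]
\end{thm}

\begin{proof}
We compare each geodesic through $o$ with its neighbours which miss $o$ by a distance close to $b$, and then average.

\emph{Step 1: three geodesics from one point.}
Let $x=\gamma_\omega(\rho)$, let $e\in T_xM$ be the unit vector pointing to $o$, and let $\eta\perp e$ be a unit vector. Set
\[
u_\beta=\cos\beta\,e+\sin\beta\,\eta,\qquad
n_\beta=-\sin\beta\,e+\cos\beta\,\eta.
\]
Let $k_\beta(t)$ be the sectional curvature of the plane obtained by parallel transport of the span of $u_\beta,n_\beta$ along $t\longmapsto\exp_x(tu_\beta)$. By (\ref{xray}) and Theorem \ref{identities}(3), for $\ell\leq2\rho$,
\begin{equation}\label{linearized}
g_\beta(\ell):=\ip{G_x(\ell u_\beta)n_\beta}{n_\beta}
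=\int_0^\ell\frac{(\ell-t)^2}\ell\,k_\beta(t)\,dt+O(\kappa^2).
\end{equation}

Let $b=\rho\sin\beta\in[a,2a]$ with $\beta$ acute, so that $\beta=O(a^\tau)$. Put
\[
L=\tfrac32\rho,\qquad\ell_\pm=\frac L{\cos\beta\pm\sin\beta},\qquad\xi=e+\eta.
\]
The two vectors $\ell_\pm u_{\pm\beta}$ have inner product $L$ with $\xi$, and $Le$ is their convex combination with weights $(\cos\beta\pm\sin\beta)/(2\cos\beta)$. Also $\ip\xi{n_{\pm\beta}}=\cos\beta\mp\sin\beta$. Theorem \ref{LM} therefore gives
\[
g_0(L)\leq\sum_\pm\mu_\pm\,g_{\pm\beta}(\ell_\pm),\qquad
\mu_\pm=\frac{\cos2\beta}{2\cos\beta}(\cos\beta\mp\sin\beta).
\]

Here $\sum\mu_\pm=1+O(\beta^2)$, $\ell_\pm-L=O(\beta\rho)$, and $\sum\mu_\pm(\ell_\pm-L)=O(\beta^2\rho)$. On $[\rho,2\rho]$, the function $\ell\longmapsto(\ell-t)_+^2/\ell$ is $O(\rho)$, and its derivative is $O(1)$ with Lipschitz constant $O(1/\rho)$. By Taylor's formula, for $0\leq t\leq2\rho$,
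\[
\sum_\pm\mu_\pm\frac{(\ell_\pm-t)_+^2}{\ell_\pm}
\leq\frac\rho6\,h(t-\rho)+C\beta^2\rho,\qquad
h(s):=\Big(1-\frac{2s}\rho\Big)_+^2.
\]
The left side vanishes for $t\geq T:=\frac74\rho$.

Now average over $\eta$ with the uniform probability measure $d\eta$. Replacing $\eta$ by $-\eta$ exchanges $g_\beta$ and $g_{-\beta}$. So (\ref{linearized}) and $k_\beta\geq0$ give
\begin{equation}\label{three}
\iint_0^Th(t-\rho)k_0\,dt\,d\eta
\leq\iint_0^T\big[h(t-\rho)+Ca^{2\tau}\big]k_\beta\,dt\,d\eta+C\kappa^2/\rho.
\end{equation}
We shall integrate this against $\chi(b)\,db\,d\omega$. The left side becomes
\begin{equation}\label{left}
\int\chi(b)\,db\int_0^\rho K(r)W(r)\,dr,\qquad W(r):=h(r)+h(-r).
\end{equation}

\emph{Step 2: averaging the neighbouring geodesics.}
Let $Z=\nabla c(o,\cdot)$ and $\gamma(t)=\exp_x(tu_\beta)$. By (\ref{small}) and Theorem \ref{identities}(1), $\nabla Z=\Id+O(\kappa)$ on $B(o,3\rho)$. Since $Z(x)=-\rho e$, in a parallel frame along $\gamma$ we have
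\begin{equation}\label{Z}
Z(\gamma(t))=(t-\rho\cos\beta)\,u_\beta+b\,n_\beta+O(\kappa\rho),\qquad0\leq t\leq T.
\end{equation}
In particular $\gamma(T)\in B(o,\rho)$. As $c(o,\gamma(t))$ is convex in $t$, the point $\gamma(t)$ lies in $B(o,\rho)$ for all $0<t\leq T$. Consequently the map
\[
(\omega,\eta,b,t)\longmapsto u=\dot\gamma(t)
\]
is an injection into the unit tangent bundle $SB(o,\rho)$ of that ball.

Let $dm$ be the Liouville measure, divided by the product of the volumes of the unit spheres $S^{n-1}$ and $S^{n-2}$. By Santal\'o's formula, which expresses its invariance under the geodesic flow, it pulls back to
\begin{equation}\label{santalo}
\begin{split}
dm&=\cos\beta\;j_o(\rho\omega)\rho^{n-1}\,d\omega\;\sin^{n-2}\beta\,d\beta\,d\eta\;dt\\
&=j_o(\rho\omega)\,b^{n-2}\,d\omega\,d\eta\,db\,dt.
\end{split}
\end{equation}

For a unit vector $u$, let $\tilde s=\ip Zu$ and $\tilde b=|Z-\tilde su|$, and let $\sec(Z,u)$ be the curvature of the plane of $Z$ and $u$. Take $u=\dot\gamma(t)$. Then (\ref{Z}) gives
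\[
\tilde b=b+O(\kappa\rho),\qquad\tilde s=t-\rho+O(a^{2\tau}\rho+\kappa\rho),
\]
and $(Z-\tilde su)/\tilde b=n_\beta+O(\kappa\rho/a)$. The Jacobi operator of $u$ is non-negative, so its norm is at most $\Ric(u,u)$. Hence
\[
k_\beta(t)=\sec(Z,u)+O(\kappa\rho/a)\,\Ric(u,u).
\]
The function $\Psi(b)=b^{2-n}\chi(b)$ is $O(a^{1-n})$ and has Lipschitz constant $O(a^{-n})$. On $[-2\rho,2\rho]$, the function $h$ is bounded and has Lipschitz constant $O(1/\rho)$. Together with (\ref{jacobian}), these facts give
\[
\begin{split}
&\chi(b)\big[h(t-\rho)+Ca^{2\tau}\big]k_\beta(t)\\
&\quad\leq j_o(\rho\omega)\,b^{n-2}\,\Psi(\tilde b)\big[h(\tilde s)+C'a^{2\tau}\big]\sec(Z,u)
+C'\frac{\kappa\rho}{a^2}\Ric(u,u).
\end{split}
\]
By (\ref{xray}), the last term integrates to $O(\kappa^2/a)$ over $t\in[0,T]$ and $b\in[a,2a]$. The other term is non-negative. So by (\ref{santalo}), the integral of the right side of (\ref{three}) against $\chi(b)\,db\,d\omega$ is at most
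\begin{equation}\label{liouville}
\int_{SB(o,\rho)}\Psi(\tilde b)\big[h(\tilde s)+Ca^{2\tau}\big]\sec(Z,u)\,dm+C\kappa^2/a.
\end{equation}

We evaluate this in polar coordinates about $o$. At distance $r$, write $u=\cos\psi\,\partial_r+\sin\psi\,\eta'$, so that $\tilde b=r\sin\psi$ and $\tilde s=r\cos\psi$. The mean of $\sec(Z,u)$ over $\eta'$ is $\Ric(\partial_r,\partial_r)/(n-1)$. Since $j_o\leq1$, the integral in (\ref{liouville}) is at most
\begin{equation}\label{right}
\begin{split}
&\int_0^\rho K(r)\,r\int_0^\pi\chi(r\sin\psi)\big[h(r\cos\psi)+Ca^{2\tau}\big]\,d\psi\,dr\\
&=\int\chi(b)\int_b^\rho K\,(1+P_b)\Big[W\big(\sqrt{r^2-b^2}\big)+2Ca^{2\tau}\Big]dr\,db.
\end{split}
\end{equation}

\emph{Step 3: removing the weight.}
The function $W$ equals $2+8r^2/\rho^2$ for $0\leq r\leq\rho/2$, and $(1+2r/\rho)^2$ for $r\geq\rho/2$. It is therefore increasing, with $2\leq W\leq2+8r^2/\rho^2$. Since $r^2P_b\leq b^2(1+P_b)$, for $b\leq2a$ we get
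\[
(1+P_b)\,W\big(\sqrt{r^2-b^2}\big)-W(r)\leq WP_b\leq2P_b+32a^{2\tau}(1+P_b).
\]
Moreover $\int_0^r\chi(b)(1+P_b(r))\,db\leq C$ for every $r$. Indeed, $1+P_b(r)\leq2$ on the support of $\chi$ if $r\geq4a$, while for $r\leq4a$ we can use $\chi\leq C/a$ and $\int_0^r(1+P_b)\,db=\pi r/2$. We have shown that (\ref{left}) is at most (\ref{right}) plus $C\kappa^2/a$. Subtracting $\int\chi(b)\int_b^\rho KW\,dr\,db$ from both, and using $W\geq2$ on the left, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curvature}]
Set $K=0$ on $(\frac14,\infty)$, and define
\[
Q(b)=\frac1b\int_0^bK\,dr+\frac1b\int_b^\infty\Big(1-\sqrt{1-b^2/r^2}\Big)K\,dr.
\]
Then
\begin{equation}\label{Qbounds}
\frac1b\int_0^bK\,dr\leq Q(b)\leq\frac Cb.
\end{equation}
For fixed $r$, the kernel defining $Q$ is locally absolutely continuous in $b$. Its derivative is $-1/b^2$ for $b>r$, and $P_b(r)/b^2$ for $b<r$. Hence $Q$ is locally absolutely continuous, and
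\[
-b^2Q'(b)=\int_0^bK\,dr-\int_b^\infty KP_b\,dr\leq\int_0^bK\,dr-\int_b^\rho KP_b\,dr.
\]
Let $\bar Q(a)=\int\phi(s)Q(as)\,ds$, so that $a^2\bar Q'(a)=\int\chi(b)\,b^2Q'(b)\,db$. By (\ref{Qbounds}), $\int_0^\rho K\leq2\rho\,\bar Q(\rho)$. Also $\kappa^2\leq a^{2+\tau}$, because $(1-\lambda/4)(2+2\lambda)\geq2+\lambda$. Theorem \ref{meanvalue} now gives
\[
-\bar Q'(a)\leq Ca^{\tau-1}\big(1+\bar Q(a^{1-\tau})\big)\qquad\text{for }0<a\leq a_0,
\]
where $a_0=a_0(n)<1$. Put $S(a)=1+\sup_{a'\geq a}\bar Q(a')$, which is finite by (\ref{Qbounds}). Integration yields
\[
S(a)\leq S(a_0)+C\tau^{-1}a_0^\tau\,S(a)\qquad\text{for }0<a\leq a_0.
\]
Decrease $a_0$ so that $C\tau^{-1}a_0^\tau\leq\frac12$. Then $S(a)\leq2S(a_0)\leq C(n)$. Letting $a\to0$ and using (\ref{Qbounds}) once more, we obtain $K(0)\leq C(n)$.
\end{proof}

\section{Compactness, Rigidity and Examples}

In this section, we deduce the theorems of the Introduction and illustrate their hypotheses.

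\begin{proof}[Proof of Theorem \ref{main}]
For $x\in B(p,r)$ we have $\theta_x(2r)\geq2^{-n}\vartheta$. By Theorem \ref{injectivity}, $\inj\geq r/C$ on $B(p,r)$ for some $C=C(n,\vartheta)\geq1$. Rescale so that $r/C=1$, and apply Theorems \ref{radial} and \ref{curvature}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Theorem \ref{main}, with $r=2D$, gives uniform bounds $0\leq\sec\leq C$ and $\inj\geq1/C$. Closed $n$-manifolds with uniform two-sided curvature bounds, bounded diameter and volume bounded below have finitely many diffeomorphism types \cite{Ch}, and are precompact in $C^{1,\alpha}$ modulo diffeomorphisms \cite{GrWu,Pe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
The hypothesis on the volume does not depend on $p$. Apply Theorem \ref{main} at any point, with fixed $\vartheta$, along a sequence $r\to\infty$. The manifold is flat and has infinite injectivity radius.
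\end{proof}

\begin{proof}[Proof of Theorem \ref{discont}]
If all these optimal maps were continuous, Theorem \ref{necessary} would give \Aw\ and \CI. Theorem \ref{main}, with $r=2D$, would then bound the curvature.
\end{proof}

\begin{ex}[Flattened ellipsoids]
The hypersurface $|y|^2+z^2/\eps^2=1$ in $\Real^n\times\Real$, with $\eps\leq1$, has diameter at most $\pi$ and volume at least $2\omega_n$. Along its rim there are planes of curvature $\eps^{-2}$. So Theorem \ref{discont} applies for small $\eps$. For $n=2$ this recovers the example of \cite{FiRiVi1}, without a computation of the MTW curvature.
\end{ex}

\begin{ex}[The volume hypothesis is needed]\label{collapse}
The metric
\[
dr^2+\frac{\eps^2\sin^2r}{\eps^2+\sin^2r}\,d\psi^2
\]
on $S^2$ is the base of a Riemannian submersion from the product of the unit sphere with a circle of radius $\eps$. It satisfies \Aw\ and \CI\ by the results of Kim and McCann \cite{KiMc}. Its diameter is $\pi$, its area is $O(\eps)$, and its curvature at the poles is $1+3\eps^{-2}$.
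\end{ex}

\begin{ex}[A singular limit which requires collapse]
Let $X$ be the quotient of a flat torus $T^2$ by $y\longmapsto-y$. It is a Gromov-Hausdorff limit of the flat manifolds $(T^2\times S^1)/\mathbf Z_2$, where the circle shrinks and $\mathbf Z_2$ acts on it by a half turn. These satisfy \Aw\ and \CI. The space $X$ is homeomorphic to $S^2$, but it is not a limit of surfaces satisfying these conditions. Such surfaces would have areas bounded below, by the continuity of volume for non-negatively curved spaces \cite{BuGrPe}, and Theorem \ref{compact} would exclude the four cone points of $X$.
\end{ex}

\section{Appendix: Identities for Jacobi Fields}

This appendix contains the proof of Theorem \ref{identities}. The arguments are standard, and are given to fix signs and normalizations.

\begin{proof}[Proof of Theorem \ref{identities}]
Let $J$ be the Jacobi field with $J(0)=u$ and $J(1)=0$.

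(1) The gradient of $c(\cdot,y)$ at $x$ is $-\exp_x^{-1}y$. Differentiating in the direction $u$ shows that the Hessian sends $u$ to $-J'(0)=u-G(v)u$. For $u=v$ we have $J(s)=(1-s)v$, so $G(v)v=0$.

(2) There are no conjugate points, so $J$ minimizes the index form $\int_0^1|X'|^2-\ip{R_sX}X\,ds$ among fields with its boundary values. The minimum is $-\ip{J'(0)}u=|u|^2-\ip{G(v)u}u$. Compare this with the value at $X=(1-s)u$.

(3) The field $X=J-(1-s)u$ vanishes at both ends and solves $X''=-R_sJ$. Hence $\sup|X|\leq k(|u|+\sup|X|)$, and so $\sup|X|\leq2k|u|$. Finally,
\[
G(v)u=X'(0)=\int_0^1(1-s)^2R_su\,ds+\int_0^1(1-s)R_sX\,ds,
\]
and the last integral has norm at most $2k^2|u|$.

(4) Let $Y$ and $Y_1$ be the matrix solutions of the Jacobi equation with $Y(0)=Y_1'(0)=0$ and $Y'(0)=Y_1(0)=\Id$. Then $\mathcal J(tv)=-tY(t)^{-1}Y_1(t)$. Constancy of the Wronskians gives
\[
Y^{\mathsf T}Y'=Y'^{\mathsf T}Y,\qquad
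Y^{\mathsf T}Y_1'-Y'^{\mathsf T}Y_1=-\Id,
\]
and therefore $(Y^{-1}Y_1)'=-(Y^{\mathsf T}Y)^{-1}$. Differentiating $G(tv)/t=\Id/t-Y^{-1}Y_1$ at $t=1$, we get
\[
\Id+H(v)=\big(Y(1)^{\mathsf T}Y(1)\big)^{-1}.
\]
Since $Y(1)$ is the differential of $\exp_x$ at $v$, the result follows.
\end{proof}

\end{document}
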